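\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.82]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\emph{\underline{#1}}:}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{result}{Main result}
\numberwithin{equation}{section}

\title{Stability of solitary waves in Fermi-Pasta-Ulam-Tsingou chains\\ with polynomial, singular, and Hertzian potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Herrmann and Matthies proved that fast solitary waves in FPUT chains are stable if the potential has an algebraic singularity of order $m>1$. We prove the stability of fast waves for a class that contains algebraic singularities of every order, logarithmic singularities, exponential potentials, and polynomial potentials, among them the classical cubic and quartic ones. In the polynomial case the high-energy limit is a homogeneous chain, which has neither explicit waves nor a small parameter. We treat it by showing that waves of \emph{every} speed are stable in a class of granular chains that includes the Hertz law with any exponent. We also prove that for strictly convex potentials there is at most one compressive solitary wave of each supersonic speed.

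The proofs combine the total positivity of the tent kernel with a virial identity for the linearized chain, whose sign follows from a sharp inequality for log-concave functions.
\end{abstract}

\noindent Keywords: \emph{lattice solitary waves, high-energy limit, granular chains, asymptotic stability}\\
MSC (2020): 37K60, 37K40, 37K45

{\small\tableofcontents}

\section{Introduction}

We study the Fermi-Pasta-Ulam-Tsingou (FPUT) chain
\begin{equation}\label{chain}
\dot r_j=v_j-v_{j+1},\qquad \dot v_j=F(r_{j-1})-F(r_j),\qquad F=\Phi',\qquad j\in\mathbb Z,
\end{equation}
with energy $H=\sum_j\big(\frac12v_j^2+\Phi(r_j)\big)$. Here $r_j$ is the compression of the $j$-th spring, so its sign is opposite to that in \cite{HM19}. Let $\chi$ be the indicator function of $[-\frac12,\frac12]$ and let $\Lambda=\chi*\chi=(1-|x|)_+$. Localized solutions of the form $r_j=R(j+\frac12-ct)$, $v_j=V(j-ct)$ are described by
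\begin{equation}\label{tw}
c^2R=\Lambda*F(R),\qquad cV=\chi*F(R).
\end{equation}
By a \emph{wave} we mean a continuous solution $R\ge0$, $R\not\equiv0$, which tends to $0$ at $\pm\infty$ and whose speed exceeds the sound speed, $c>c_s:=F'(0)^{1/2}$.

The existence of waves is well understood \cite{FW94}, but their stability has been proved in few situations. Friesecke and Pego \cite{FP} treated the KdV limit $c\downarrow c_s$, Mizumachi \cite{Miz09} extended their result to the energy space, and Mizumachi and Pego \cite{MP08} treated the integrable Toda chain. Herrmann and Matthies \cite{HM19} proved stability for large $c$ if $\Phi$ has a singularity of order $m>1$ and the relative correction to it has order $k>1$, $k\ne m$. They left the ranges $m\le1$ and $k\le1$ open. As far as we know, theirs is the only earlier result for large waves in non-integrable chains. It covers neither polynomial potentials nor Nesterenko's wave in a Hertzian chain \cite{Nes83,EP05}.

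Uniqueness is known in the KdV limit \cite{FP}, locally in the high-energy limit \cite{Tre04,HM17,HM19}, and for bilinear nonlinearities under a shape constraint \cite{HM21}. The general question is listed as open in \cite{HM20}.

\subsection{Setting of the problem and main results}

\begin{assumption}[interaction potential]\label{ass}
We have $\Phi\in C^2(-\infty,r_*)$ with $0<r_*\le\infty$, $\Phi(0)=F(0)=0$, $F'>0$ on $(0,r_*)$, and $\Phi(r)\to\infty$ as $r\to r_*$. On $(-\infty,0)$ either $F'>0$ or $F\equiv0$.
\end{assumption}

Negative $r$ matter only in Main result~\ref{R4}. If $F'(0)>0$, the solutions considered there stay in a small neighborhood of $[0,r_*)$. Potentials that lose convexity under strong tension, such as the cubic and Lennard-Jones potentials, are therefore admissible as well.

\begin{result}[uniqueness at all speeds]\label{R1}
For each $c>c_s$ there is at most one wave up to translation. After centering, this wave $R_c$ is even, satisfies $R_c'<0$ on $(0,\infty)$, is nondegenerate, and depends in a $C^1$ way on $c$. It exists for every $c>c_s$ if $F(r)/r$ is strictly increasing on $(0,r_*)$ and $\Phi(r)/r^2\to\infty$ as $r\to r_*$.
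\end{result}

We write $W(c,\xi)=\big(R_c(j+\frac12-\xi),V_c(j-\xi)\big)_{j\in\mathbb Z}$ and $h(c)=H(W(c,\xi))$. Let $X_a=\ell^2_a\times\ell^2_a$ with $\|u\|_a^2=\sum_j e^{2aj}|u_j|^2$, where the weight always satisfies
\begin{equation}\label{weight}
a>0,\qquad 2c_s\sinh(a/2)<ca .
\end{equation}
Let $(\Sigma u)_j=u_{j+1}$. The \emph{monodromy operator} $M$ on $X_a$ is the time-$1/c$ map of the linearization of \eqref{chain} about $W(c,ct)$, followed by $\Sigma$. We call the wave \emph{linearly stable} if $1$ is an isolated eigenvalue of $M$ with algebraic multiplicity two, and the rest of the spectrum lies in the open unit disc.

Using the local exponent $\theta(r)=rF'(r)/F(r)$, we distinguish three classes.
\begin{itemize}
\item[(P)] \emph{Power growth}: $r_*=\infty$ and $\theta(r)\to\alpha\in(1,\infty)$ as $r\to\infty$.
\item[(S)] \emph{Steep or singular}: $F'$ is nondecreasing near $r_*$, and $\theta\to\infty$, $\Phi^2F'/(rF^3)\to0$ as $r\to r_*$.
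\item[(G)] \emph{Granular}: $r_*=\infty$, and $\theta$ is nonincreasing on $(0,\infty)$ with $1<\inf\theta\le\sup\theta<\infty$.
\end{itemize}
Class (P) contains $F=r+r^2$, $F=r+r^3$, every nonlinear polynomial force allowed by Assumption~\ref{ass}, and the precompressed Hertz law. Class (S) contains the singularities of \cite{HM19} for \emph{all} $m>0$ and $k>0$, because for these $\Phi^2F'/F^3=O(r_*-r)$. It also contains $F=r/(1-r)$ and $F=\sinh r$. Class (G) contains $F=r_+^\alpha$ and $F=r_+^\alpha\tanh r$ for every $\alpha>1$.

\begin{result}[stability at high energy]\label{R2}
Assume \textup{(P)} or \textup{(S)} and let $a>0$. For all sufficiently large $c$, the wave $R_c$ exists and is linearly stable.
\end{result}

\begin{result}[stability at all speeds]\label{R3}
Assume \textup{(G)}. For all $c>0$ and $a>0$, the wave $R_c$ exists and is linearly stable.
\end{result}

Our nonlinear statement uses the relative energy $\mathcal E(U|W)=H(U)-H(W)-\langle H'(W),U-W\rangle\ge0$.

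\begin{result}[nonlinear stability]\label{R4}
Let $R_c$ be linearly stable, for instance as in Main result~\ref{R2} or~\ref{R3}. There are $\eta_0,C,b>0$ with the following property. If a solution $U=(r,v)$ of \eqref{chain} satisfies
\[
\|U(0)-W(c,0)\|_{\ell^2}^2+\|U(0)-W(c,0)\|_a\le\eta\le\eta_0,
\]
then there are $c_+,\xi_+$ with $|c_+-c|+|\xi_+|\le C\eta$ such that, for $\xi(t)=c_+t+\xi_+$ and all $t\ge0$,
\[
e^{-a\xi(t)}\|U(t)-W(c_+,\xi(t))\|_a\le C\eta e^{-bt},\qquad \mathcal E\big(U(t)\,|\,W(c_+,\xi(t))\big)\le C\eta .
\]
If $F'(0)>0$, the last estimate gives $\|U(t)-W(c_+,\xi(t))\|_{\ell^2}\le C\sqrt\eta$.
\end{result}

Other initial phases reduce to this one by a lattice shift and continuous dependence on the data. Perturbations in the energy space are discussed at the end of \S\ref{s:crit}.

\subsection{Discussion and proof strategy}

In \S\ref{s:waves} we use that $\Lambda$ is log-concave, hence totally positive of order two. The resulting oscillation lemma follows the classical Gantmacher--Krein argument \cite{Kar68}, and uniqueness follows by sliding one wave across another. Total positivity in Fourier space is a known tool for dispersive PDEs, see \cite{AL26} and the references there. It has also been used to propagate monotonicity in the Choquard equation \cite{XZZ26}.

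For class (S) the waves approach the hard-sphere limit of \cite{FM02,Tre04}. In \S\ref{s:hard} we show that $M$ then converges in norm to an explicit operator. This requires no approximate profile and no convergence rate, which is why the restrictions on $m$ and $k$ disappear.

For class (P) the limit is a Hertzian chain, so we need Main result~\ref{R3}. Its core is the exclusion of eigenvalues $z\ne1$ with $|z|=1$ in \S\ref{s:ineq} and \S\ref{s:virial}. The idea of a virial identity whose weight is built from the wave comes from Martel's work on generalized KdV equations \cite{Mar06}. A chain, however, has two families of outgoing waves. We need a different, one-sided quadratic form, and we control its boundary term by the symplectic flux. A homotopy to the hard-sphere limit then excludes unstable eigenvalues.

Some hypothesis near $r_*$ is necessary in Main result~\ref{R2}: Proposition~\ref{counter} shows that convexity of the force is not enough. We do not settle stability at \emph{moderate} speeds for chains with $c_s>0$, such as $F=r+r^2$. Our proof of the sign condition in Lemma~\ref{sign} uses (G) in an essential way.

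\section{Family of nonlinear waves}\label{s:waves}

In this section we prove Main result~\ref{R1} and then study the waves of class (G). Replacing $F$ by $F(\lambda\,\cdot)/(\lambda c^2)$ and rescaling time normalizes the speed to $1$, divides the amplitude by $\lambda$, and changes $M$ by a similarity. We therefore assume $c=1$ whenever $c$ is not displayed. We write
\[
f=F(R),\quad p=F'(R),\quad p_\infty=F'(0)<1,\quad V_\pm(x)=V(x\pm\tfrac12)=\int_0^1f(x\pm s)\dd s,
\]
so that
\begin{equation}\label{ids}
R=\Lambda*f,\qquad R'=V_+-V_-=\Lambda*(pR'),\qquad R''=f(\cdot+1)+f(\cdot-1)-2f .
\end{equation}

\subsection{Elementary properties}

Put $\hat\Lambda(b)=\int\Lambda(x)e^{bx}\dd x=4b^{-2}\sinh^2(b/2)$ and $\triangle=\{s,t>0,\ s+t<1\}$.

\begin{lemma}[decay and first integral]\label{basic}
Every wave is positive. If $b>0$ and $p_\infty\hat\Lambda(b)<1$, then $R\le Ce^{-b|x|}$. Moreover,
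\begin{equation}\label{first}
\Phi(R(x))=\iint_\triangle f(x+s)f(x-t)\dd s\dd t .
\end{equation}
If $R$ is even and nonincreasing on $(0,\infty)$, then
\begin{equation}\label{amp}
\int_0^1f\le R(0)\le f(0),\qquad \Phi(R(0))\le R(0)^2 .
\end{equation}
\end{lemma}
\begin{proof}
The zero set of $R$ is closed, and it is open by \eqref{ids}. Hence it is empty. Choose $\kappa>p_\infty$ with $\kappa\hat\Lambda(b)<1$, and $L$ with $f\le\kappa R$ for $|x|\ge L$. Choose $C$ with $R\le Ce^{-b|x|}$ for $|x|\le L+1$. Since $\Lambda*e^{-b|\cdot|}\le\hat\Lambda(b)e^{-b|\cdot|}$, the number $m=\sup(R-Ce^{-b|x|})_+$ satisfies $m\le\kappa m$, so $m=0$.

Both sides of \eqref{first} vanish at infinity and have the derivative $f(V_+-V_-)$. On the right this is seen by integrating $(\partial_s-\partial_t)[f(x+s)f(x-t)]$ over $\triangle$. Finally, $R(0)=2\int_0^1(1-s)f(s)\dd s\ge\int_0^1f$ by Chebyshev's inequality, and \eqref{first} gives $\Phi(R(0))\le(\int_0^1f)^2$.
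\end{proof}

\subsection{Oscillation theory and uniqueness}

For a continuous function $q>0$ with limit $p_\infty$ at $\pm\infty$, set $K_q\phi=\sqrt q\,\Lambda*(\sqrt q\,\phi)$ on $L^2(\R)$. This operator is self-adjoint and nonnegative. It is a compact perturbation of $p_\infty\Lambda*$, so its essential spectrum lies in $[0,p_\infty]$. Its min-max values $\lambda_1(q)\ge\lambda_2(q)\ge\dots$ are continuous with respect to uniform convergence of $q$, and those exceeding $p_\infty$ are eigenvalues.

\begin{lemma}[oscillation]\label{osc}
If $\lambda_1>p_\infty$, then $\lambda_1>\lambda_2$ and $\lambda_1$ has a positive eigenfunction $\phi_1$. If $\lambda_2>p_\infty$, then $\lambda_2>\lambda_3$, and the corresponding eigenfunction $\phi_2$ has exactly one zero, at which it changes sign.
\end{lemma}
\begin{proof}
Consider a symmetric integral operator on a connected open set whose kernel is continuous, nonnegative, and positive on the diagonal, and suppose that its norm is an eigenvalue. If $\phi$ is a corresponding eigenfunction, so is $|\phi|$. The zero set of $\phi$ is then open and closed. Thus $\phi$ never vanishes and the eigenvalue is simple. This proves the first claim.

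The exterior square of $K_q$ acts on $L^2(\{x_1<x_2\})$. Up to positive factors its kernel is
\[
\Lambda(x_1-y_1)\Lambda(x_2-y_2)-\Lambda(x_1-y_2)\Lambda(x_2-y_1).
\]
This is nonnegative since $\Lambda$ is log-concave, and it equals $1-\Lambda(x_1-x_2)^2>0$ on the diagonal. The norm of the exterior square is $\lambda_1\lambda_2$, attained at $\phi_1\wedge\phi_2$. By the first paragraph this eigenvalue is simple, so $\lambda_3<\lambda_2$. Also $\phi_1\wedge\phi_2$ never vanishes, so $\phi_2/\phi_1$ is strictly monotone. It changes sign because $\phi_2\perp\phi_1$.
\end{proof}

\begin{theorem}[uniqueness and nondegeneracy]\label{uniq}
Any two waves with the same speed are translates of each other. After centering, $R$ is even and $R'<0$ on $(0,\infty)$. Moreover $\lambda_1(p)>\lambda_2(p)=1>\lambda_3(p)$. In particular, every solution of $S=\Lambda*(pS)$ with $\sqrt p\,S\in L^2$ is a multiple of $R'$.
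\end{theorem}
\begin{proof}
Let $R_1,R_2$ be waves, and put
\[
D_\tau=R_1(\cdot-\tau)-R_2,\qquad p_\tau=\int_0^1F'(R_2+sD_\tau)\dd s .
\]
Then $\sqrt{p_\tau}D_\tau$ is a fixed point of $K_{p_\tau}$.

\step{Large shifts} With $q_i=F(R_i)/R_i$, the positive function $\sqrt{q_i}R_i$ is fixed by $K_{q_i}$. Hence $\lambda_1(q_i)=1>\lambda_2(q_i)$. Take a partition $\eta_1^2+\eta_2^2=1$ with Lipschitz constants $O(1/|\tau|)$, such that $\eta_1=0$ for $x/\tau\le\frac13$ and $\eta_2=0$ for $x/\tau\ge\frac23$. As $|\tau|\to\infty$, the function $p_\tau$ is uniformly close to $q_1(\cdot-\tau)$ on the support of $\eta_1$, and to $q_2$ on that of $\eta_2$. Since $\Lambda$ has compact support,
\[
\langle\phi,K_{p_\tau}\phi\rangle=\langle\eta_1\phi,K_{q_1(\cdot-\tau)}\eta_1\phi\rangle+\langle\eta_2\phi,K_{q_2}\eta_2\phi\rangle+o(1)\|\phi\|^2 .
\]
Imposing two orthogonality conditions gives $\lambda_3(p_\tau)\le\max_i\lambda_2(q_i)+o(1)<1$. Moreover $D_\tau(0)<0<D_\tau(\tau)$, so $1\neq\lambda_1(p_\tau)$. Hence $\lambda_2(p_\tau)=1$ for large $|\tau|$. The sign pattern of $D_\tau$ is $(-,+)$ for large positive $\tau$ and $(+,-)$ for large negative $\tau$.

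\step{Continuation} Let $J$ be an unbounded interval on which $D_\tau\not\equiv0$. The set of $\tau\in J$ with $\lambda_2(p_\tau)=1$ is nonempty and closed. It is also open, because $\lambda_1>1>\lambda_3$ at its points and $1$ is always an eigenvalue. So $D_\tau$ has exactly one zero for every $\tau\in J$. Each of the two sign patterns is an open condition in $\tau$, so the pattern is constant on $J$.

\step{Conclusion} The case $J=\R$ is thus impossible, which means that $D_\tau\equiv0$ for some $\tau$. Applying this to $R$ and $R(-\,\cdot)$ shows that a translate of $R$ is even. Now take $R_1=R_2=R$ even and $J=(0,\infty)$. The only zero of $D_\tau$ is $\tau/2$, so $R$ decreases on $(0,\infty)$. Letting $\tau\to0$ gives $\lambda_2(p)=1$, and Lemma~\ref{osc} with $\phi_2=\sqrt p\,R'$ gives the remaining claims.
\end{proof}

From now on all waves are centered.

\subsection{Existence and smooth parameter dependence}

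We use the following condition, in which $0<r_0<r_1<r_*$ and $0<\kappa<1$:
\begin{equation}\label{cond}
F(r)\le\kappa r\quad\text{on }[0,r_0],\qquad 2\Phi(r)\le\kappa rF(r)\quad\text{on }[r_0,r_1].
\end{equation}

\begin{lemma}[compactness]\label{comp}
Under \eqref{cond}, a wave with $R(0)\le r_1$ satisfies $R(0)>r_0$ and $R\le Ce^{-|x|/C}$, where $C$ depends only on $\kappa$, $r_1$, and $F(r_1)/F(r_0)$. Suppose that $F$ satisfies \eqref{cond}, that $F_n\to F$ in $C^1[0,r_1]$, and that $F_n$ has a wave with $R_n(0)\le r_1$. Then $F$ has a wave $R$, and $R_n\to R$, $p_n\to p$ uniformly.
\end{lemma}
\begin{proof}
The lower bound follows from \eqref{amp}. If $x\ge1$ and $R(x)\ge r_0$, then \eqref{first} gives
\[
f(x+1)^2\le2\Phi(R(x))\le\kappa R(x)f(x)\le\kappa f(x-1)^2 .
\]
Hence $R\le r_0$ beyond some controlled point $L$. For $x\ge L+1$ we have $R(x)\le f(x-1)\le\kappa R(x-1)$, which proves the decay. For large $n$, the $F_n$ satisfy \eqref{cond} with a common $\kappa$, and $|R_n'|\le F_n(r_1)$. The Arzel\`a--Ascoli theorem and Theorem~\ref{uniq} finish the proof.
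\end{proof}

Let $\mathcal X_b$ be the space of even continuous functions with $\sup e^{b|x|}|R|<\infty$.

\begin{theorem}[family of waves]\label{exist}
If a wave exists and $p_\infty\hat\Lambda(b)<1$, then waves exist for all nearby speeds and $c\mapsto R_c\in\mathcal X_b$ is $C^1$. A wave exists whenever \eqref{cond} holds and $\Phi(r_1)>r_1^2$.
\end{theorem}
\begin{proof}
Redefine $F(r)=F'(0)r$ for $r<0$. Bounded solutions of \eqref{tw} are then nonnegative, since their negative part satisfies $R_-\le(c_s/c)^2\Lambda*R_-$. On $\mathcal X_b$ the operator $1-p_\infty\Lambda*$ is invertible by a Neumann series, and $S\mapsto\Lambda*((p-p_\infty)S)$ is compact. By Theorem~\ref{uniq}, the linearization of \eqref{tw} has no even kernel, so it is invertible. The implicit function theorem gives the first claim.

For the second claim, let $F^0=\varepsilon(e^{\beta r}-1)$ be the Toda force, with $\varepsilon$ fixed by $F^0(r_0)=r_0/2$. It satisfies \eqref{cond} for some $\kappa<1$, and $\Phi^0(r_1)>r_1^2$ if $\beta$ is large. It has the explicit wave
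\[
R=\beta^{-1}\log\big(1+\sinh^2\nu\,\operatorname{sech}^2\nu x\big),\qquad \varepsilon\beta\sinh^2\nu=\nu^2 .
\]
Since $\Phi^0/r^2$ increases, \eqref{amp} gives $R(0)<r_1$. Both hypotheses persist along $F^s=(1-s)F^0+sF$. The set of $s\in[0,1]$ that admit a wave with $R(0)<r_1$ is open by the implicit function theorem. It is closed by Lemma~\ref{comp}, because \eqref{amp} rules out $R(0)=r_1$.
\end{proof}

If $F(r)/r$ is strictly increasing, then $2\Phi<rF$ for all $r>0$. Theorems~\ref{uniq} and~\ref{exist} therefore prove Main result~\ref{R1}.

\subsection{Log-concavity and monotonicity in the speed}

\begin{lemma}[waves in class (G)]\label{classG}
Assume \textup{(G)}. Then $c_s=0$, waves exist for all $c>0$, and:
\begin{enumerate}
\item[(i)] $f$ is log-concave;
\item[(ii)] $R$ and $p$ decay faster than any exponential, while $|R'|/R\le Ce^{C|x|}$;
\item[(iii)] $\partial_cR_c\ge0$ and $h'(c)>0$.
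\end{enumerate}
\end{lemma}
\begin{proof}
Existence follows from Main result~\ref{R1}. We write $\theta$ for $\theta(R(x))$, which is even and nondecreasing in $|x|$. Put
\[
\mu=-R'/R,\qquad \mathcal K\phi=R^{-1}\Lambda*(f\phi),\qquad \mathcal T\phi=\mathcal K(\theta\phi).
\]
The map $\phi\mapsto\sqrt p\,R\phi$ identifies $\mathcal T$ on $L^2(pR^2\dd x)$ with $K_p$. Since $\phi_1$ is even, Theorem~\ref{uniq} shows that the largest eigenvalue of $\mathcal T$ on odd functions is $1$. It is simple, with eigenfunction $\mu$.

\step{Invariant cones} The operator $\mathcal K$ averages with respect to the weight $k(x,y)f(y)\dd y$, where $k=\Lambda(x-y)$. Hence $(\mathcal K\phi)'(x)$ is the covariance of $\phi$ and $\partial_x\log k(x,\cdot)$ for this weight. The latter function equals $\operatorname{sgn}(y-x)/(1-|x-y|)$, which increases with $y$. So $\mathcal K$ preserves monotonicity.

For even $\phi$ we use $k=\Lambda(x-y)+\Lambda(x+y)$ on $x,y>0$. For $x+y>1$ the logarithmic derivative is unchanged. For $x+y<1$ it equals $-1/(1-x)$ if $y<x$ and $0$ if $y>x$. It is again nondecreasing in $y$. So $\mathcal K$ also preserves the class of even functions that are nondecreasing in $|x|$.

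\step{Proof of (i) and (ii)} The functions $\mathcal T^n\tanh$ are odd and nondecreasing, and they converge to a positive multiple of $\mu$. Thus $\mu$ and $-f'/f=\theta\mu$ are nondecreasing. The decay follows from Lemma~\ref{basic} and $p\le CR^{\inf\theta-1}$. For $x\ge\frac12$ we have
\[
R(x+\tfrac12)\ge\tfrac18f(x)\ge C^{-1}R(x)^{\sup\theta}.
\]
So the convex function $-\log R$ grows at most exponentially, and hence so does its derivative $\mu$.

\step{Proof of (iii)} Differentiating \eqref{tw} shows that $\phi=\partial_cR/R$ is even and $C^1$, satisfies $\phi=\mathcal T\phi-2$, and that $R\phi$ and $(R\phi)'$ are bounded. Choose the sign in $\psi=\pm\phi$ so that $\psi(0)\ge0$, and write
\[
\psi=\psi_1-\zeta,\qquad \psi_1(x)=\psi(0)+\int_0^{|x|}(\psi')_+,\qquad \zeta(x)=\int_0^{|x|}(\psi')_- .
\]
We have $\zeta\le C(1+|x|)/R$, so $\zeta\in L^2(pR^2\dd x)$. Both $\mathcal T\psi_1$ and $\mathcal T\zeta$ are nondecreasing in $|x|$, and $\psi'=(\mathcal T\psi_1)'-(\mathcal T\zeta)'$. Therefore $\zeta'\le(\mathcal T\zeta)'$ on $(0,\infty)$.

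Split $\zeta=\zeta^{\rm o}+2\zeta^-$, where $\zeta^{\rm o}=\zeta\operatorname{sgn}$ and $\zeta^-=\zeta1_{x<0}$. The function $\mathcal T\zeta^-$ is nonincreasing. For $x>0$ we obtain
\[
\zeta^{\rm o}(x)\le\mathcal T\zeta^{\rm o}(x)-2\big(\mathcal T\zeta^-(0)-\mathcal T\zeta^-(x)\big)\le\mathcal T\zeta^{\rm o}(x).
\]
Testing with $\mu=\mathcal T\mu$ shows that both inequalities are equalities. Thus $\zeta^{\rm o}$ is a multiple of $\mu$, and $\mathcal T\zeta^-(0)=\mathcal T\zeta^-(1)=0$. The latter makes $\zeta$ vanish on $[-1,0]$, so $\zeta\equiv0$.

Hence $\psi\ge\psi(0)\ge0$ and $\mathcal T\psi(0)\ge\psi(0)$. This excludes $\psi=-\phi$, so $\phi\ge0$ and $\phi\not\equiv0$. Finally, averaging $H(W(c,\xi))$ over $\xi$ and using \eqref{tw} gives $h=\int\big(\frac12RF(R)+\Phi(R)\big)\dd x$. Therefore $h'>0$.
\end{proof}

\section{Linear and nonlinear orbital stability}

We first reduce nonlinear to linear stability and treat the hard-sphere limit. Then we derive the virial identity and combine the results.

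\subsection{Neutral modes and the criterion for nonlinear stability}\label{s:crit}

By \eqref{weight}, Theorem~\ref{exist} applies with some $b>a$. Together with \eqref{ids}, it shows that $W$ is a $C^1$ map into $X_a\cap X_{-a}$. We differentiate the solution $W(c,ct+\xi)$ with respect to $\xi$ and $c$, and we linearize the conservation of energy. At $\xi=0$ this gives
\begin{equation}\label{jordan}
\begin{gathered}
M\partial_\xi W=\partial_\xi W\neq0,\qquad M\partial_cW=\partial_cW+c^{-1}\partial_\xi W,\\
\langle H'(W),(M-1)\,\cdot\,\rangle=0,\qquad\langle H'(W),\partial_\xi W\rangle=0,\qquad\langle H'(W),\partial_cW\rangle=h'(c).
\end{gathered}
\end{equation}
For a linearly stable wave we thus have $X_a=\operatorname{span}\{\partial_\xi W,\partial_cW\}\oplus E^s$, where $M$ has spectral radius below $1$ on $E^s$. The nonzero functional $H'(W)$ vanishes on $E^s$. Hence \emph{linear stability implies} $h'(c)\neq0$.

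\begin{lemma}[openness]\label{open}
Let $M_n$ be monodromy operators of waves, and let $M_n\to M_\infty$ in norm. If $M_\infty$ has the spectral property that defines linear stability, then so does $M_n$ for large $n$.
\end{lemma}
\begin{proof}
For large $n$, the spectrum of $M_n$ consists of a part inside the open unit disc and a part near $1$ whose Riesz projection has rank two. The Jordan block in \eqref{jordan} exhausts the second part.
\end{proof}

The next proof is a discrete-time version of the argument in \cite[Part II]{FP}. We include it because we allow $F'(0)=0$ and assume only $F\in C^1$.

\begin{proof}[Proof of Main result~\ref{R4}]
We have $|H(U)-h(c)|\le C\eta$. By energy conservation the solution is global, and $F'$ is bounded on the interval of values that the $r_j$ can take. Fix $N$ with $\|M^N|_{E^s}\|\le\frac14$. The map $(c',\xi,w)\mapsto W(c',\xi)+w$ is a $C^1$ chart from a neighborhood of $(c,0,0)$ in $\R^2\times E^s$ onto a neighborhood of $W(c,0)$ in $X_a$. Below, $o(1)$ refers to $\eta\to0$.

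\step{One step} Suppose that
\[
\Sigma^{nN}U(t_n)=W(c_n,\xi_n)+w_n,\qquad w_n\in E^s,\qquad |c_n-c|+|\xi_n|+\|w_n\|_a=O(\eta),
\]
as is the case for $t_0=0$. Put $t_{n+1}=t_n+(N-\xi_n)/c_n$. On $[t_n,t_{n+1}]$ define
\[
W_n(t)=W(c_n,\xi_n+c_n(t-t_n)),\qquad d(t)=\Sigma^{nN}U(t)-W_n(t).
\]
The difference $d$ solves a linear chain whose coefficients are difference quotients of $F$. These are bounded, so $\|d(t)\|_a\le C\|w_n\|_a$. It follows that
\[
\mathcal E(\Sigma^{nN}U|W_n)=H(U)-h(c_n)-\langle H'(W_n),d\rangle=O(\eta).
\]
Every summand of $\mathcal E$ is nonnegative. By Assumption~\ref{ass}, the compressions of $\Sigma^{nN}U$ and $W_n$ therefore differ by $o(1)$ uniformly in $j$. If $F\equiv0$ on $(-\infty,0)$, this holds for their positive parts. In both cases the difference quotients are uniformly within $o(1)$ of the coefficients of the linearization about $W(c,c(t-t_n))$. Hence
\[
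\Sigma^{(n+1)N}U(t_{n+1})=W(c_n,0)+M^Nw_n+o(1)\|w_n\|_a .
\]
In the chart this reads
\[
|c_{n+1}-c_n|+|\xi_{n+1}|\le o(1)\|w_n\|_a,\qquad \|w_{n+1}\|_a\le\tfrac12\|w_n\|_a .
\]

\step{Conclusion} For small $\eta$ these bounds close the induction and give $c_n=c_++O(2^{-n}\eta)$. The sequence $nN+\xi_n-c_+t_n$ has increments $O(2^{-n}\eta)$, and we call its limit $\xi_+$. Since $t_n\le Cn$, the weighted estimate follows. The bound for $\mathcal E$ follows as above.
\end{proof}

Suppose that $\Phi\in C^4$ and $F'(0)>0$. Mizumachi \cite[\S4]{Miz09} derives stability under perturbations that are small only in $\ell^2\times\ell^2$ from four hypotheses, which are also recalled at the end of \cite[\S3]{HM19}. They are convexity of $\Phi$ on the range of the wave, smooth dependence of $W$ in $X_a\cap X_{-a}$, the condition $h'\ne0$, and exponential decay in $X_a$ of linearized solutions that are symplectically orthogonal to the two neutral modes. This symplectic complement is $E^s$, because the symplectic form is invariant under $M$ and $h'\ne0$. So, for such potentials, the energy-space statement \cite[Main result 3]{HM19} also extends to the waves of Main result~\ref{R2}.

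\subsection{The hard-sphere limit}\label{s:hard}

Since $\|\Sigma\|=e^{-a}<1$, every perturbation in $X_a$ has the form $(u_j-u_{j+1},\dot u_j)$ for a unique displacement $u\in\ell_a^2$. The linearized chain becomes
\begin{equation}\label{lin}
\ddot u_j=P_{j-1}(u_{j-1}-u_j)-P_j(u_j-u_{j+1}),\qquad P_j(t)=p(j+\tfrac12-t).
\end{equation}
In particular, $M$ depends continuously on $p\in L^\infty$.

\begin{proposition}[stability near hard spheres]\label{hard}
Let the forces $F_n$ have waves with speed $1$ and $R_n(0)=1$. Assume:
\begin{enumerate}
\item[(H1)] $F_n'\to0$ uniformly on $[0,\varrho]$ for every $\varrho<1$;
\item[(H2)] for every $\kappa>0$ there is $\varrho<1$ such that $\Phi_n/F_n\le\kappa$ and $\Phi_n^2F_n'/F_n^3\le\kappa$ on $[\varrho,1]$ for all large $n$.
\end{enumerate}
Then $R_n$ is linearly stable for large $n$.
\end{proposition}
\begin{proof}
We drop the index $n$, and $o(1)$ refers to $n\to\infty$.

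\step{Limit profile} Fix $0<x\le\frac12$. By \eqref{amp} we have $f(x)\le1/x$. Together with \eqref{first} this gives, for every $\varrho<1$,
\[
x^2f(2x)^2\le\Phi(R(x))\le\Phi(\varrho)+(1-\varrho)/x .
\]
By (H1) we get $\Phi(R(x))\to0$, and $f\to0$ uniformly away from $0$. Since $\int\Lambda f=1$, we conclude that $R\to\Lambda$ uniformly. For fixed $0<\delta\le\frac14$ it follows that $R'(\pm\delta)\to\mp1$, $R''(\pm\delta)\to0$, and $p\to0$ uniformly on $|x|\ge\delta$.

On $I=[-\delta,\delta]$ we have $|R'|\le2$ and $R''=-2f+\varepsilon$, where $\varepsilon=f(\cdot+1)+f(\cdot-1)\to0$ in $C^1(I)$. The function $E=\frac12R'^2+2\Phi(R)$ satisfies $E'=\varepsilon R'$. Hence $E\to\frac12$ uniformly on $I$.

Given a small $\kappa$, fix $\delta\le\kappa$ such that (H2) holds on $[1-2\delta,1]$. Put
\[
\gamma=\Phi(R)/f,\qquad \omega=\Phi(R)p/f^2,\qquad\text{so that}\qquad\gamma'=(1-\omega)R' .
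\]
On $I$ we have $\gamma\le\kappa$, and hence $\int_I\omega|R'|=O(\kappa)$. Where $|R'|<\frac12$ we have $\Phi(R)\ge\frac18$, and hence $\omega\le8\kappa f$. Altogether $\int_I\omega=O(\kappa)$.

\step{The collision} Consider \eqref{lin} for $x=\frac12-t\in I$, with data of norm one at $x=\delta$. Let $m$ be the supremum of $\|u\|_a$ over this interval. All $P_j$ with $j\ne0$ are uniformly $o(1)$. Thus $u_0+u_1$ and $(u_j)_{j\ne0,1}$ have accelerations of size $o(1)m$. The difference $T(x)=u_0-u_1$ solves $T''+2pT=\psi$ with $|\psi|\le o(1)m$.

We use the two functionals
\[
A=R'T'-R''T,\qquad B=\gamma T'-\tfrac12R'T .
\]
The second is modeled on the formula for the derivative of a period function \cite{Chi87}. Direct computation gives
\[
A'=R'\psi-\varepsilon'T,\qquad B'=(\tfrac12-\omega)A+\gamma\psi-\omega\varepsilon T,\qquad\gamma A-R'B=(E-\gamma\varepsilon)T .
\]
These identities imply $|T|\le C+o(1)m$, and therefore $m\le C$. Consequently $A$ and $B$ vary by $O(\kappa)$ on $I$. At $x=\pm\delta$ we have $(A,B)=(\mp T',\pm\frac12T)$ up to a relative error $O(\kappa)$. So $(T,T')$ changes sign across $I$, up to $O(\kappa)$.

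\step{Limit operator} Up to $O(\kappa)$, the flow across $I$ is therefore the operator $\Pi$ that exchanges $(u_0,\dot u_0)$ and $(u_1,\dot u_1)$. Outside $I$ the flow converges to the free flow $\ddot u=0$, which commutes with $\Pi$. Since $\kappa$ is arbitrary, $M$ converges in norm to $M_\infty=\Sigma\Pi Z$, where $Z(u,\dot u)=(u+\dot u,\dot u)$.

The permutation $\Sigma\Pi$ fixes the site $0$ and moves every other site to the left. Hence $M_\infty$ is the direct sum of a $2\times2$ Jordan block with eigenvalue $1$ and an operator whose $k$-th power has norm $O(ke^{-ak})$. Lemma~\ref{open} applies.
\end{proof}

\subsection{An inequality for log-concave functions}\label{s:ineq}

\begin{lemma}[triangle versus square]\label{ineq}
Let $f$ be positive, continuous, and log-concave on $[-1,1]$. Put
\[
I_\triangle=\iint_\triangle f(s)f(-t)\dd s\dd t,\qquad I_\square=\iint_{[0,1]^2}f(s)f(-t)\dd s\dd t,\qquad I_0=f(0)\int\Lambda f .
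\]
If $I_0>2I_\triangle$, then $(I_\square-I_\triangle)(I_0-I_\triangle)<I_\triangle^2$.
\end{lemma}
The inequality is sharp: for exponentials $f$ both the hypothesis and the conclusion become equalities.
\begin{proof}
Let $s,t$ be independent random variables on $[0,1]$ with densities $\rho$ and $\sigma$ proportional to $f(s)$ and $f(-t)$. Then
\[
\pi:=\frac{I_\triangle}{I_\square}=\mathbb P(s+t<1),\qquad b:=\frac{I_0}{I_\square}=\rho(0)\,\mathbb E(1-t)+\sigma(0)\,\mathbb E(1-s).
\]
We must show that $b>2\pi$ implies $b(1-\pi)<\pi$. We first make both densities exponential, without changing $\pi$ or decreasing $b$.

\step{Replacing one density} Let $\tilde\rho$ be the density proportional to $e^{\kappa s}$ on $[0,1]$, where $\kappa\in\R$ is chosen so that $\pi$ is unchanged. Suppose $\tilde\rho\neq\rho$, and put $D(u)=\int_0^u(\tilde\rho-\rho)$ and $w(u)=\sigma(1-u)$. Then $D(0)=D(1)=0$ and $\int_0^1Dw=0$.

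Since $\log(\rho/\tilde\rho)$ is concave and $D$ takes both signs, $\tilde\rho-\rho$ has the sign pattern $(+,-,+)$. So $\delta:=\tilde\rho(0)-\rho(0)\ge0$, and for some $u_0$ we have $D\ge0$ on $[0,u_0]$ and $D\le0$ on $[u_0,1]$. The change of $b$ equals
\begin{equation}\label{change}
\delta\int_0^1u\,w(u)\dd u+w(1)\int_0^1D .
\end{equation}
We claim that it is nonnegative in two cases.

(a) \emph{$\sigma$ is nonincreasing.} Then $w(u_0)\int D=\int D\,(w(u_0)-w)\ge0$.

(b) \emph{$\sigma$ is nondecreasing and $\rho$ is nonincreasing.} Then $\pi$ is at least its value for uniform $s$, so $\kappa\le0$. On the first interval of the sign pattern, $\rho/\tilde\rho$ is nondecreasing. Hence $\tilde\rho-\rho=\tilde\rho\,(1-\rho/\tilde\rho)\le\delta$ there, and $D(u)\le\delta u$ on all of $[0,1]$. Since $w\ge w(1)$, we get
\[
-w(1)\int D=\int D\,(w-w(1))\le\delta\int u\,w(u)\dd u .
\]

As $f$ is unimodal, we may assume by symmetry that $\rho$ is nonincreasing. We first replace $\sigma$, using (a) with the roles exchanged. The new $\sigma$ is monotone, so we can then replace $\rho$ by (a) or (b).

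\step{Two exponentials} We may now assume that the product $f(s)f(-t)$ equals $G=e^{\kappa s+\kappa't}$. Put $\Xi=-(\kappa+\kappa')$ and $y=1-s-t$, and let $\langle\cdot\rangle$ be the average over $\triangle$ with weight $G$.

The reflection $(s,t)\mapsto(s+y,t+y)$ maps $\triangle$ onto the other half of the square. The vector field $yG\,(1,1)$ has divergence $-2G-\Xi yG$, and its flux out of $\triangle$ is $-I_0$. Hence
\[
\frac{I_\square-I_\triangle}{I_\triangle}=\langle e^{-\Xi y}\rangle,\qquad \frac{I_0-I_\triangle}{I_\triangle}=1+\Xi\langle y\rangle .
\]
The hypothesis gives $\Xi>0$. The variable $y$ has a log-concave density supported in $[0,1]$. Subtract it from the exponential density on $[0,\infty)$ with the same mean. The difference annihilates affine functions and has the sign pattern $(+,-,+)$. Its integral against the strictly convex function $e^{-\Xi y}$ is therefore positive. This says that $\langle e^{-\Xi y}\rangle<(1+\Xi\langle y\rangle)^{-1}$.
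\end{proof}

\begin{lemma}[interlacing]\label{sign}
Assume \textup{(G)}. Then, for all $x\in\R$,
\begin{equation}\label{inter}
\frac{f(x-1)}{V_-(x)}<\frac{p(x)V_-(x)}{f(x)}<\frac{f(x)}{V_+(x)} .
\end{equation}
\end{lemma}
\begin{proof}
We use $p=\theta f/R$ and Lemma~\ref{classG}(i). For $s,t\in[0,1]$, log-concavity gives
\[
f(x-1)f(x-1+s+t)\le f(x-1+s)f(x-1+t).
\]
Integration yields $f(x-1)R\le V_-^2<\theta V_-^2$, which is the first inequality.

For the second, apply Lemma~\ref{ineq} to $f(x+\cdot)$. Here $I_\square=V_+V_-$ and $I_0=fR$, while $I_\triangle=\Phi(R)$ by \eqref{first}. Since the local exponent is nonincreasing, $F(r')\le F(r)(r'/r)^{\theta(r)}$ for $0\le r'\le r$. Thus $I_0\ge(\theta+1)I_\triangle>2I_\triangle$. Lemma~\ref{ineq} gives $\theta(I_\square-I_\triangle)<I_\triangle$. Therefore $\theta V_+V_-<(\theta+1)I_\triangle\le fR$.
\end{proof}

\subsection{A virial identity and the spectrum on the unit circle}\label{s:virial}

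For a solution of \eqref{lin} in $\ell^2_a$, we interlace the displacements with the partial sums of the momenta:
\[
Y_{2j}=u_j,\qquad Y_{2j+1}=\sum_{i>j}\dot u_i,\qquad Q_{2j}=1,\qquad Q_{2j+1}=P_j .
\]
Then \eqref{lin} becomes
\begin{equation}\label{Y}
\dot Y_n=Q_n(Y_{n-1}-Y_{n+1}).
\end{equation}
By \eqref{ids}, this system has the positive solution $g_{2j}=V(j-t)$, $g_{2j+1}=f(j+\frac12-t)$. We put $k_n=g_{n-1}/g_n$ and $\Gamma_n=Q_nk_n$. At $x=\frac12-t$, the three terms in \eqref{inter} are $\Gamma_0$, $\Gamma_1$, $\Gamma_2$. Since $\Gamma_{n+2}(t+1)=\Gamma_n(t)$, Lemma~\ref{sign} says that \emph{$\Gamma_n$ is strictly increasing in $n$}.

\begin{lemma}[virial identity]\label{virial}
Every complex solution of \eqref{Y} satisfies $\dot e_n+d_n=J_n-J_{n-1}$, where
\begin{align*}
e_n&=k_n|Y_n|^2-\RE\bar Y_{n-1}Y_n,\qquad\qquad d_n=\frac{\Gamma_n-\Gamma_{n-1}}{k_n}\,|k_nY_n-Y_{n-1}|^2,\\
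J_n&=\frac{\Gamma_n}{k_{n+1}}|Y_n|^2-2\Gamma_n\RE\bar Y_nY_{n+1}+Q_n\RE\bar Y_{n-1}Y_{n+1}.
\end{align*}
Moreover, $\frac{\mathrm d}{\mathrm dt}\IM\bar Y_{n-1}Y_n=L_{n-1}-L_n$ with $L_n=Q_n\IM\bar Y_{n-1}Y_{n+1}$.
\end{lemma}
\begin{proof}
The last identity is immediate from \eqref{Y}. For the first we may take $Y$ real. The equation for $g$ gives $\dot k_n+Q_{n-1}=(\Gamma_{n-1}-\Gamma_n)k_n+\Gamma_n/k_{n+1}$, and the equation for $Y$ gives
\[
\dot e_n=(\dot k_n+Q_{n-1})Y_n^2+2\Gamma_nY_n(Y_{n-1}-Y_{n+1})-Q_nY_{n-1}^2+Q_nY_{n-1}Y_{n+1}-Q_{n-1}Y_{n-2}Y_n .
\]
Now add $d_n=(\Gamma_n-\Gamma_{n-1})(k_nY_n^2-2Y_{n-1}Y_n+Y_{n-1}^2/k_n)$ and use $\Gamma_n/k_n=Q_n$.
\end{proof}

\begin{theorem}[spectrum on the unit circle]\label{circle}
Assume \textup{(G)}. The spectrum of $M$ in $|z|>e^{-a}$ consists of isolated eigenvalues of finite multiplicity. The only one on the unit circle is $z=1$, and its algebraic multiplicity is two.
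\end{theorem}
\begin{proof}
Since $p$ vanishes at infinity, $M$ is a compact perturbation of $\Sigma Z$, whose spectral radius is $e^{-a}$. This proves the first claim. We call a function \emph{negligible} if it decays faster than any exponential.

\step{The eigenvalue $1$} An eigenvector gives $u_j-u_{j+1}=S(j+\frac12-t)$, where $S=O(e^{-ax})$ and $S''=\Lambda''*(pS)$. The function $S-\Lambda*(pS)$ is affine and tends to $0$ at $+\infty$, so it vanishes. Since $p$ is negligible, $\sqrt p\,S\in L^2$. By Theorem~\ref{uniq}, the eigenspace is spanned by $\partial_\xi W$. By \eqref{jordan} and $h'>0$, no vector in $\partial_cW+\mathbb C\,\partial_\xi W$ lies in the range of $M-1$. Hence the multiplicity is two.

\step{The integrated identity} Now consider an eigenvector with $|z|=1$, $z\ne1$. The corresponding solution satisfies $Y_{n+2}(t+1)=zY_n(t)$, and hence $|Y_n(t)|\le C_ne^{at}$ for all $t\in\R$. Since $J_{-1}(t)=J_1(t+1)$, Lemma~\ref{virial} gives
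\begin{equation}\label{int}
\int_{-\tau}^{\tau}(d_0+d_1)\dd t=(e_0+e_1)(-\tau)+\int_{-\tau}^{-\tau+1}J_1\dd t-(e_0+e_1)(\tau)-\int_\tau^{\tau+1}J_1\dd t .
\end{equation}
In what follows, profiles are evaluated at $x=\frac12-t$. Note that $k_0=\Gamma_0<\Gamma_1$, that $k_1=\Gamma_1/p$, and that $0<\Gamma_1/k_2=\Gamma_1/\Gamma_2<1$.

\step{Ahead of the wave} Let $t\to-\infty$. The function $p$ is comparable to $f/R$, which decreases for $x>0$. Integrating $\dot Y_1=p\,(Y_0-Y_2)$ from $-\infty$ therefore gives $|Y_1|\le Cp$. So $Y_{\pm1}$ are negligible, and by \eqref{Y} so are $Y_0$ and $Y_2$. By Lemma~\ref{classG}(ii),
\[
\Gamma_1=\theta\,(V_+-R')/R\le p+\theta|R'|/R
\]
grows at most exponentially. Thus $e_0$, $e_1$, and $J_1$ tend to $0$.

\step{Behind the wave} Let $t\to+\infty$. Now $V_-\le f$, so $\Gamma_1\le p$ is negligible. The derivative $\dot Y_1$ is negligible as well. So for some $\sigma\in\mathbb C$, both $Y_1-\sigma$ and $Y_{-1}-\bar z\sigma$ are negligible. We discard the terms $k_0|Y_0|^2$, $k_1|Y_1|^2$, and $\Gamma_1|Y_1|^2/k_2$, which enter \eqref{int} with a minus sign. This leaves
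\[
\int_{-\tau}^{\tau}(d_0+d_1)\dd t\le\RE\big((z+1)\bar\sigma Y_0(\tau)\big)+o(1).
\]
The last identity in Lemma~\ref{virial}, integrated in the same way, gives
\[
\IM\big(\bar Y_{-1}Y_0+\bar Y_0Y_1\big)(\tau)=\int_\tau^{\tau+1}L_1\dd t\to0,
\qquad\text{hence}\qquad \IM\big((z-1)\bar\sigma Y_0(\tau)\big)\to0 .
\]
The number $(z+1)/(z-1)$ is purely imaginary. Therefore $\RE\big((z+1)\bar\sigma Y_0(\tau)\big)\to0$.

\step{Conclusion} Since $d_n\ge0$, we get $d_0\equiv d_1\equiv0$, and then $d_n\equiv0$ for all $n$ by periodicity. As $\Gamma_n>\Gamma_{n-1}$, the quotient $Y_n/g_n$ does not depend on $n$. By \eqref{Y} it does not depend on $t$ either. So $Y$ is a nonzero multiple of $g$, which forces $z=1$. This is a contradiction.
\end{proof}

\subsection{Exclusion of unstable eigenvalues and conclusion}

\begin{proof}[Proof of Main result~\ref{R3}]
Normalize $c=1$ and consider $F_s(r)=r^sF(r)$ for $r\ge0$ and $s\ge0$. These forces belong to (G) and have the local exponents $\theta+s$. With $\bar\theta=\sup\theta$ we have
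\begin{equation}\label{sand}
(s+2)\,\Phi_s\le rF_s\le(s+1+\bar\theta)\,\Phi_s .
\end{equation}
By \eqref{amp}, the amplitudes of their waves are locally bounded in $s$. Lemma~\ref{comp} then shows that the monodromy operator $M_s$ is norm continuous in $s$.

By Theorem~\ref{circle}, every $M_s$ meets the unit circle only in the algebraically double eigenvalue $1$. The total multiplicity of the spectrum in $|z|>1$ is therefore finite and locally constant in $s$. It remains to show that it vanishes for large $s$.

Rescale the amplitude to $1$. This preserves \eqref{sand} and the bounds on the local exponent. From $\Phi_s(1)\le1$ we get $F_s(1)\le s+1+\bar\theta$, and on $(0,1]$ we obtain
\[
F_s'(\varrho)\le(s+1+\bar\theta)^2\varrho^s,\qquad\frac{\Phi_s}{F_s}\le\frac1{s+2},\qquad\frac{\Phi_s^2F_s'}{F_s^3}\le\frac{s+\bar\theta}{(s+2)^2}.
\]
So (H1) and (H2) hold along every sequence $s\to\infty$, and Proposition~\ref{hard} applies.
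\end{proof}

\begin{proof}[Proof of Main result~\ref{R2}]
\step{Existence} By l'H\^opital's rule, $rF/\Phi$ tends to $\alpha+1$ in case (P) and to $\infty$ in case (S). In both cases $\Phi/r^2\to\infty$. So the second inequality in \eqref{cond} holds on some interval $[r_0,r_*)$. The first holds for $F/c^2$ once $c$ is large, and Theorem~\ref{exist} provides a wave.

Now let $c_n\to\infty$. It suffices to prove linear stability along a subsequence. The amplitudes $A_n$ satisfy $c_n^2\le F(A_n)/A_n$ by \eqref{amp}, so $A_n\to r_*$. The forces
\[
F_n(\varrho)=\frac{F(A_n\varrho)}{c_n^2A_n}
\]
have waves of speed and amplitude $1$, and $\Phi_n(1)\le1\le F_n(1)$.

\step{Class (S)} Condition (H2) follows from the limits of $\Phi/(rF)$ and $\Phi^2F'/(rF^3)$. If $r_*<\infty$, then (H1) follows from $F_n'=c_n^{-2}F'(A_n\,\cdot)$.

If $r_*=\infty$, take $0<\varrho<\varrho'<\varrho''<1$. Then $F_n(\varrho'')\le1/(1-\varrho'')$, and $\theta\to\infty$ gives $F_n(\varrho')\to0$. Since $F'$ is eventually nondecreasing,
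\[
\max_{[0,\varrho]}F_n'\le\frac{F_n(\varrho')}{\varrho'-\varrho}+\frac{C}{c_n^2}\to0 .
\]
In both cases Proposition~\ref{hard} applies.

\step{Class (P)} Here $F_n(1)$ is bounded, and we may assume $F_n(1)\to k\ge1$. Since $\theta\to\alpha$, we get $F_n\to k\varrho^\alpha$ in $C^1_{\rm loc}(0,1]$. For $1<\alpha'<\alpha$ we also have $F_n'\le C\varrho^{\alpha'-1}+Cc_n^{-2}$ on $[0,1]$. So the convergence holds in $C^1[0,1]$.

By Lemma~\ref{comp}, the monodromy operators converge in norm to that of the wave for the Hertz force $k\varrho_+^\alpha$. That wave is linearly stable by Main result~\ref{R3}, and Lemma~\ref{open} completes the proof.
\end{proof}

We finally show that Main result~\ref{R2} fails without a hypothesis near $r_*$. For the role of the sign of $h'$, see also \cite{CKVX17}.

\begin{proposition}[convex forces are not enough]\label{counter}
There is a potential as in Assumption~\ref{ass}, with $F$ convex on $[0,\infty)$, such that waves exist for all $c>c_s$ and $h'$ changes sign at arbitrarily large speeds. In particular, there are arbitrarily fast waves that are not linearly stable.
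\end{proposition}
\begin{proof}
Choose $b_n\to\infty$ with $b_{n+1}/b_n\to\infty$. Let $F$ be convex on $[0,\infty)$ and strictly convex near $0$, with $F'=9^n$ on $[b_{n-1}+1,b_n]$. Main result~\ref{R1} gives waves for all $c>c_s$. The rescaled forces satisfy
\[
F_n(\varrho)=\frac{F(b_n\varrho)}{9^nb_n}\to\varrho+8(\varrho-1)_+\quad\text{locally uniformly.}
\]
By \eqref{amp}, their waves with speeds $1$ and $\sqrt2$ have amplitudes in $[1,4]$ for large $n$.

The forces $F_n/2$ satisfy \eqref{cond} uniformly, with $r_0=1.1$ and $r_1=4$. By Lemma~\ref{comp}, the energies at speed $\sqrt2$ remain bounded.

At speed $1$, every locally uniform limit $R$ of the profiles is even and unimodal, with $R(0)\ge1$ and $R\ge\Lambda*R$. Since $R$ has a limit at infinity, $\int_{-L}^L(R-\Lambda*R)\to0$ as $L\to\infty$. So $R=\Lambda*R$, and $R$ is constant. The energies at speed $1$ therefore diverge.

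Scaling back gives $h(3^n)>h(\sqrt2\cdot3^n)$ for large $n$. On the other hand, $h(c)\ge\Phi(R_c(0))\to\infty$ as $c\to\infty$. Hence $h'$ changes sign at arbitrarily large speeds. At its zeros linear stability fails, as noted after \eqref{jordan}.
\end{proof}

\appendix
\section{List of symbols}
\begin{tabular}{lll}
$\Phi$, $F$, $\theta$ & potential, force, local exponent $rF'/F$ & \S1.1\\
$R$, $V$, $W$, $h$ & wave profiles, lattice state, energy & \eqref{tw}, \S1.1\\
$\Lambda$, $f$, $p$, $V_\pm$ & tent kernel, $F(R)$, $F'(R)$, $V(\cdot\pm\frac12)$ & \eqref{ids}\\
$K_q$, $\lambda_i$ & symmetrized convolution operator, min-max values & \S2.2\\
$X_a$, $\Sigma$, $M$ & weighted space, shift, monodromy operator & \S1.1\\
$Y_n$, $g_n$, $k_n$, $\Gamma_n$ & interlaced variables and virial weights & \S\ref{s:virial}
\end{tabular}

\end{document}
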